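\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\vp}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bourgain's $\Lambda(p)$-theorem in non-commutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p>2$ we construct sets of $N^{2/p}$ integers in $[1,N]$ which satisfy the non-commutative Khintchine inequality in $L_p$ with constant $N^{o(1)}$. We deduce that, for all $0<p<\infty$, these inequalities can be realized with bounded constants by $n$ signs on a probability space with $n^{\max(1,p/2)+\vp}$ points. This answers a question of Pisier. We also prove the exact analogue of Bourgain's theorem in the Schatten classes: for every $p>2$ there is a set of matrix units which is unconditional in $S_p$ and in no $S_q$ with $q>p$. All the exponents are optimal.
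\end{abstract}

2020 MSC 46L52, 46L07, 43A46, 47B10

\bigskip

Bourgain \cite{B} solved Rudin's $\Lambda(p)$-problem \cite{Ru} for $p>2$ by showing that among $N$ characters one can find $N^{2/p}$ which satisfy the Khintchine inequality in $L_p$, with a constant depending only on $p$. Other proofs appear in \cite{T} and, very recently, in \cite{BIK}. All of them choose the characters at random and then control the entropy of the set of possible coefficients. Such arguments give no information when the coefficients are matrices of arbitrary size.

Let us describe the non-commutative problem. Let $(M,\tau)$ be a semifinite von Neumann algebra. For a finite sequence $x=(x_k)$ in $L_p(\tau)$ put
\[
|||x|||_p=\max\Big\{\Big\|\Big(\sum x_k^*x_k\Big)^{\frac12}\Big\|_p,\Big\|\Big(\sum x_kx_k^*\Big)^{\frac12}\Big\|_p\Big\}\qquad(2\le p<\infty),
\]
\[
|||x|||_p=\inf_{x_k=a_k+b_k}\Big\{\Big\|\Big(\sum a_k^*a_k\Big)^{\frac12}\Big\|_p+\Big\|\Big(\sum b_kb_k^*\Big)^{\frac12}\Big\|_p\Big\}\qquad(0<p<2).
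\]
An orthonormal system $\xi=(\xi_k)$ on a probability space satisfies $(K_p)$ with constant $K$ if, for all $M$ and all $x$,
\begin{equation}\label{Kp}
\Big\|\sum\xi_k\otimes x_k\Big\|_p\le K|||x|||_p\quad(p\ge2),\qquad
|||x|||_p\le K\Big\|\sum\xi_k\otimes x_k\Big\|_p\quad(p<2).
\end{equation}
The reverse inequalities always hold, with constants depending only on $p$. We write $K_p(\xi)$ for the best $K$. The Rademacher functions satisfy $(K_p)$ by theorems of Lust-Piquard \cite{LP} for $p>1$, Lust-Piquard and Pisier \cite{LPP} for $p=1$, and Pisier and Ricard \cite{PR} for $p<1$. For a set of characters, $p>2$ and $M=B(\ell_2)$, \eqref{Kp} defines the $\Lambda(p)_{cb}$-sets of Harcharras \cite{Har}.

When $p$ is an even integer the norm can be expanded, and sets of the largest possible size are obtained by combinatorial means \cite{Har,HNO}. As far as we know, nothing was available for the other values of $p$ beyond what follows from the even case. In particular, for $p<4$, $p\ne2$, the known systems with bounded constants on a space of $N$ points had about $N^{1/2}$ elements. Pisier \cite[\S1]{P} asked whether, for $1\le p<2$, one can reach $N^\alpha$ for every $\alpha<1$. He also raised the question of the size of unconditional sets of matrix units in $S_1^n$, for which he obtained $n^{3/2}$.

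The purpose of this paper is to find the right exponents for all $p$. We prove the following.

\begin{itemize}
\item[(A)] For $p>2$ there is $E\subset\{1,\dots,N\}$ with $|E|\ge N^{2/p}$ and $K_p(E)\le N^{o(1)}$.
\item[(B)] For $0<p<\infty$ and $\vp>0$ there are $n$ orthonormal $\pm1$-valued functions on a space of at most $n^{\max(1,p/2)+\vp}$ points, whose constant $K_p$ stays bounded as $n\to\infty$.
\item[(C)] For $p>2$ a random set of about $n^{1+2/p}$ matrix units is unconditional in $S_p^n$, with a constant depending only on $p$. For $0<p<2$ there are uniformly unconditional sets of size $n^{2-\vp}$.
\end{itemize}

We do not know how to remove the factor $N^{o(1)}$ in (A). So the existence of a $\Lambda(p)_{cb}$-set of integers which is not $\Lambda(q)$ for any $q>p$ remains open when $p$ is not even. We also leave open whether $\vp=0$ is possible in (B).

The sets in (A) are deterministic. The main new tool is an inequality for sums of positive operators whose martingale differences are supported in ``independent'' sets of times (Theorem \ref{mart}). It is combined with an induction modelled on the broad/narrow method of Bourgain and Guth \cite{BG} and on the parabolic rescaling of \cite{BD}. In this scheme it plays the part of the multilinear Kakeya inequality of \cite{BCT,Gu}. The closest non-commutative result that we know is the theorem of K\"onig and Renner \cite{KR} on sampling min-entropy in the presence of a quantum memory. As in \cite{PR}, the proof rests on analytic families of powers of a density.

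In \S\ref{s1} we recall what is needed from earlier work. Statement (A) is proved in \S\ref{s2}, and (B) is deduced in \S\ref{s3}. Statement (C) is proved in \S\ref{s4} by a separate, probabilistic argument.

We will use two standard facts. If $p\ge1$, $f_s\in L_p$ and $|c_s|\le1$, then by polar decomposition and H\"older's inequality
\begin{equation}\label{cs}
\Big\|\sum c_sf_s\Big\|_p\le\Big\|\sum|f_s|\Big\|_p^{\frac12}\Big\|\sum|f_s^*|\Big\|_p^{\frac12}.
\end{equation}
If $q\ge1$ and $b_s\ge0$, then
\begin{equation}\label{sup}
\sum\|b_s\|_q^q\le\Big\|\sum b_s\Big\|_q^q .
\end{equation}
For these and for interpolation of $L_p$-spaces we refer to \cite{PX}.

\section{Even integers and extrapolation, from \cite{Har,P,PR}}\label{s1}

For $p\ge2$ let $\alpha_p$ be the constant $K_p$ of the Rademacher functions $(r_k)$. If $h$ is an integer, $\|\sum\xi_k\otimes x_k\|_{2h}$ involves only the moments of order $2h$ of $\xi$. Hence $2h$-wise independent signs have $K_{2h}\le\alpha_{2h}$. The results of \cite{Har} are based on a refinement of this computation.

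We identify a subset $E$ of a discrete abelian group with a system of characters of the dual group. The constant $K_p(E)$ does not change under translations and injective homomorphisms. For $p\ge2$ it is subadditive under unions, so $K_p(E)\le|E|$.

One can always move the exponent towards $2$.

\begin{lem}\label{mono}
If $2\le p\le p_1<\infty$, then $K_p(\xi)\le\alpha_pK_{p_1}(\xi)$.
\end{lem}

\begin{proof}
By the operator Bessel inequality $\sum|\E(r_kF)|^2\le\E|F|^2$, the map $F\mapsto\sum\xi_k\otimes\E(r_kF)$ has norm at most $1$ on $L_2$ and at most $K_{p_1}(\xi)$ on $L_{p_1}$. Interpolate, and take $F=\sum r_k\otimes x_k$.
\end{proof}

For $1<q<2$ the norm $|||\cdot|||_q$ is dual to $|||\cdot|||_{q'}$, so $K_q(\xi)\le K_{q'}(\xi)$. The smaller exponents are reached by the next two results.

\begin{thm}[{\cite[Th. 1.1]{P}, \cite[Cor. 2.2]{PR}}]\label{extra}
Let $1<q<2$ and $0<s<q$. Then $K_s(\xi)$ is bounded in terms of $s$, $q$ and $K_q(\xi)$ only.
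\end{thm}

\begin{thm}[{\cite[Th. 2.1]{PR}}]\label{holder}
Let $0<s<q<2$, $\alpha=\frac1s-\frac12$ and $\alpha'=\frac1q-\frac12$. There are $C$ and $0<\gamma<1$, depending only on $s$ and $q$, such that for $y\in L_2(\tau)$ and $f\ge0$ with $\tau(f)=1$
\[
\|f^{\alpha'}y+yf^{\alpha'}\|_q\le C\|f^\alpha y+yf^\alpha\|_s^\gamma\,\|y\|_2^{1-\gamma}.
\]
\end{thm}

So the problem is to construct large systems for $p>2$, and notably for $p$ close to $2$.

\section{The general case $\pmb{2<p<\infty}$}\label{s2}

\begin{thm}\label{main}
Let $2<p<\infty$ and $\vp>0$. There is $C$ such that for every $N$ there is $E\subset\{1,\dots,N\}$ with $|E|\ge N^{2/p}$ and $K_p(E)\le CN^\vp$.
\end{thm}

The exponent is optimal, since constant scalar coefficients give $K_p(E)\ge c|E|^{1/2}N^{-1/p}$. We first prove a version over finite fields.

\begin{thm}\label{field}
Let $2/p=b/r$ with integers $0<b<r$. Let $\F$ be a finite field with $Q\ge\max(r,3)$ elements, and let $\vp>0$. There is $C$ such that for every $N\ge1$ there are an $\F$-vector space $G$ and $E\subset G$ with
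\[
|G|\le N,\qquad|E|\ge C^{-1}N^{\frac2p-\vp},\qquad K_p(E)\le CN^\vp .
\]
\end{thm}

Here is the key inequality. Let $\cl N_0\subset\dots\subset\cl N_n=\cl N$ be finite von Neumann algebras with the same unit, and let $\tau$ be a faithful normal finite trace on $\cl N$. Let $\E_m$ be the trace preserving conditional expectation onto $\cl N_m$. We assume that the filtration is $Q$-regular, that is
\begin{equation}\label{reg}
x\le Q\,\E_{m-1}x\qquad(0\le x\in\cl N_m,\ 1\le m\le n).
\end{equation}
Given $I_1,\dots,I_B\subset\{1,\dots,n\}$, put $\omega^s_m=\frac1p-\frac12 1_{I_s}(m)$. We say that these sets are \emph{balanced} if
\begin{equation}\label{bessel}
\sum_{s=1}^B\Big|\sum_{m=1}^n\omega^s_my_m\Big|^2\le n\sum_{m=1}^n|y_m|^2\qquad(y\in\mathbb C^n).
\end{equation}
The model is a family of pairwise independent sets of density $2/p$.

\begin{thm}\label{mart}
Let $2<p<\infty$, $\vp>0$ and $n\ge\max(B,\vp^{-1}\log B)$. Let $I_1,\dots,I_B$ be balanced. Let $f_1,\dots,f_B$ be positive elements of $\cl N$ such that
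\[
\E_m(f_s^2)=\E_{m-1}(f_s^2)\qquad\text{whenever }m\notin I_s .
\]
Then
\begin{equation}\label{key}
\Big\|\sum_sf_s\Big\|_p\le\max\Big\{\lambda\Big(\sum_s\|f_s\|_p^p\Big)^{\frac1p},\ Be^{\vp n}\max_s\big\|(\E_0f_s^2)^{\frac12}\big\|_p\Big\},
\end{equation}
where $\lambda=C_{p,Q}(1+\vp^{-1}\log B)^4$.
\end{thm}

What matters is that $\lambda$ grows more slowly than any power of $B$.

\begin{rem}
The commutative case explains the statement. Suppose that each $m$ lies in at most $2k/p$ of the sets $I_{s_1},\dots,I_{s_k}$. Then $\prod_i(\E_mf_{s_i}^2)^{p/2k}$ is a supermartingale by H\"older's inequality, so the geometric mean of the $f_{s_i}$ is controlled at time $0$. At each point, $\sum f_s$ is dominated either by a few of its terms or by such a geometric mean. This alternative has no meaning for operators. Instead we write $\|\sum f_s\|_p=\|F(0)\|^2$ for an analytic function $F$ with values in a Hilbert space. We show that $F$ is controlled at time $0$ on the line $\Re\zeta=1$. We also show that near the origin, at scale $1/n$, its oscillation is controlled by $\sum\|f_s\|_p^p$.
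\end{rem}

\begin{lem}\label{cocycle}
Let $h\in\cl N$ be positive and invertible. Put $h_m=\E_mh$ and $u_m(z)=h_m^{z/2}h_{m-1}^{-z/2}$. If $\sigma=\Re z\in[0,1]$, then $\|u_m(z)\|\le\sqrt Q$ and
\[
\|u_m(z)y\|_{2/\sigma}\le\|y\|_{2/\sigma}\qquad(y\in\cl N_{m-1}).
\]
\end{lem}

\begin{proof}
For $\sigma=0$ the operator $u_m(z)$ is unitary. For $\sigma=1$ we have $|u_m(z)|^2=h_{m-1}^{-\bar z/2}h_mh_{m-1}^{-z/2}$. This is at most $Q$ by \eqref{reg}, and its image under $\E_{m-1}$ is $1$. The three lines lemma and Stein's interpolation theorem give the other values of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mart}]
Adding a small constant to each $f_s^2$, we may assume that the $f_s$ are invertible. Put
\[
A=\sum f_s,\qquad D=\Big(\sum\|f_s\|_p^p\Big)^{\frac1p},\qquad R=\max_s\|(\E_0f_s^2)^{\frac12}\|_p .
\]
If $D\le e^{\vp n}R$, the triangle inequality gives \eqref{key}. So we assume $R\le e^{-\vp n}D$.

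Let $h=A^p/\tau(A^p)$, $\sigma=1/p'$ and $\rho=2/\sigma=2p'$. With $u_m$ as in Lemma \ref{cocycle}, define for $0\le\Re\zeta\le1$
\[
c_s(\zeta)=u_n(\sigma+\zeta\omega^s_n)\cdots u_1(\sigma+\zeta\omega^s_1)\,h_0^{\sigma/2},\qquad
F(\zeta)=\big(c_s(\zeta)f_s^{1/2}\big)_{s\le B}\in\ell_2^B(L_2).
\]
The function $F$ is analytic and bounded. At $\zeta=0$ the product telescopes to $h^{\sigma/2}$, so
\[
\|F(0)\|^2=\tau(h^\sigma A)=\|A\|_p .
\]
For a family $y=(y^s)$ write $[y]=(\sum_s\|y^s\|_\rho^\rho)^{1/\rho}$. By H\"older's inequality
\begin{equation}\label{hol}
\big\|(y^sf_s^{1/2})_s\big\|\le[y]\sqrt D .
\end{equation}
Since $\|h_0^{\sigma/2}\|_\rho=1$, Lemma \ref{cocycle} gives $\|c_s(it)\|_\rho\le1$ for real $t$. Hence
\begin{equation}\label{line0}
\|F(it)\|\le\sqrt{BD}.
\end{equation}

\noindent\textbf{Step 1.} \emph{For real $t$ we have}
\begin{equation}\label{line1}
\|F(1+it)\|\le\sqrt{BR}.
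\end{equation}
Fix $s$. Put $a_m=\E_m(f_s^2)$, $v_m=a_m^{1/4}a_{m-1}^{-1/4}$ and $\tilde u_m=u_m(\sigma+(1+it)\omega_m^s)$. Then
\[
c_s(1+it)f_s^{1/2}=\tilde u_n\cdots\tilde u_1\,\big(h_0^{\sigma/2}a_0^{1/4}\big)\,v_1^*\cdots v_n^* .
\]
The middle factor has $L_2$-norm at most $\sqrt R$. So it is enough to show that $\|\tilde u_myv_m^*\|_2\le\|y\|_2$ for $y\in\cl N_{m-1}$.

If $m\notin I_s$, then $v_m=1$ and $\sigma+\omega_m^s=1$, and Lemma \ref{cocycle} applies. If $m\in I_s$, then $\sigma+\omega_m^s=\frac12$. Write $y=y_1y_2^*$ with $y_i\in\cl N_{m-1}$ and $\|y_i\|_4^2=\|y\|_2$. Lemma \ref{cocycle}, applied to $h$ and to $f_s^2$, gives $\|\tilde u_my_1\|_4\le\|y_1\|_4$ and $\|v_my_2\|_4\le\|y_2\|_4$. This proves \eqref{line1}.

\medskip
\noindent\textbf{Step 2.} \emph{With $C_0=2p^2\sqrt Q$, we have for real $t$}
\begin{equation}\label{flat}
\|F(it)-F(0)\|\le3C_0^2(1+n^2t^2)\sqrt D .
\end{equation}
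By Cauchy's estimates, $\|u_m'\|$ and $\|u_m''\|$ are at most $C_0$ on the line $\Re z=\sigma$. Put $U_m=u_m(\sigma)$ and $U_m^s=u_m(\sigma+it\omega_m^s)$. Left multiplication by either operator is a contraction from $L_\rho(\cl N_{m-1})$ to $L_\rho(\cl N_m)$. Starting from $y_0=y_0^s=h_0^{\sigma/2}$ and $z_0^s=0$, define elements of $\cl N_m$ by
\[
y_m=U_my_{m-1},\qquad y^s_m=U_m^sy^s_{m-1},\qquad z_m^s=U_mz^s_{m-1}+\omega_m^su_m'(\sigma)y_{m-1}.
\]
Thus $y_n=c_s(0)$, $y_n^s=c_s(it)$ and $\|y_m\|_\rho\le1$. Moreover $z_m^s=\sum_{k\le m}\omega_k^sY_{k,m}$, where
\[
Y_{k,m}=U_m\cdots U_{k+1}u_k'(\sigma)y_{k-1}
\]
does not depend on $s$ and satisfies $\|Y_{k,m}\|_\rho\le C_0$. Now for any $Y_k\in L_q$ and $2\le q\le\infty$,
\[
\Big(\sum_s\Big\|\frac1n\sum_k\omega_k^sY_k\Big\|_q^q\Big)^{\frac1q}\le\Big(\frac1n\sum_k\|Y_k\|_q^q\Big)^{\frac1q}.
\]
Indeed this is \eqref{bessel} for $q=2$, it is obvious for $q=\infty$, and we can interpolate. Taking $q=\rho$ we get $[z_m]\le C_0n$.

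The remainder $e_m^s=y_m^s-y_m-itz_m^s$ satisfies $e_0^s=0$ and
\[
e_m^s=U_m^se_{m-1}^s+\big(U_m^s-U_m-it\omega_m^su_m'(\sigma)\big)y_{m-1}+it(U_m^s-U_m)z_{m-1}^s .
\]
Hence $[e_m]\le[e_{m-1}]+C_0t^2B^{1/\rho}+C_0^2t^2n$. As $B\le n$, this gives $[e_n]\le2C_0^2n^2t^2$. Therefore
\[
[c(it)-c(0)]\le C_0n|t|+2C_0^2n^2t^2,
\]
and \eqref{flat} follows from \eqref{hol}.

\medskip
\noindent\textbf{Step 3.} Consider $(F(\zeta)-F(0))/(1+n\zeta)^2$. Its norm is at most $3C_0^2\sqrt D$ on $\Re\zeta=0$ by \eqref{flat}. On $\Re\zeta=1$ it is at most $2\sqrt{BD}/n^2\le2\sqrt D$. By the maximum principle,
\[
\|F(\zeta)-F(0)\|\le3C_0^2(1+n\zeta)^2\sqrt D\qquad(0\le\zeta\le1).
\]
On the other hand, \eqref{line0}, \eqref{line1} and the three lines lemma give
\[
\|F(\zeta)\|^2\le BD(R/D)^\zeta\le BDe^{-\vp n\zeta}.
\]
We take $\zeta=(\log B)/(\vp n)$ and obtain $\|F(0)\|\le4C_0^2(1+\vp^{-1}\log B)^2\sqrt D$. Squaring gives \eqref{key}.
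\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
\emph{The construction.} Let $V=\F^r$ and let $\cl I$ be the family of $b$-element subsets of $\{1,\dots,r\}$. For $I\in\cl I$ let $\F^I\subset V$ be the corresponding coordinate subspace. Let $W\subset V$ consist of the values, at $r$ fixed distinct points of $\F$, of the polynomials of degree less than $r-b$. Then $V=\F^I\oplus W$ for every $I\in\cl I$. Fix a complement $U$ of $W$. There are linear maps $\pi_I:U\to W$ such that
\[
\F^I=\{u+\pi_Iu:u\in U\}.
\]
Let $T\ge1/\vp$ be an integer, and put $\Sigma=U^T$ and $B=|\Sigma|=Q^{bT}$. The constant $\lambda$ of Theorem \ref{mart} is polynomial in $T$, so we can fix $T$ with
\begin{equation}\label{T}
2\lambda\le e^{\vp rT}.
\end{equation}
Let $P=|\cl I|^B$. Choose $I(s,k)\in\cl I$, for $s\in\Sigma$ and $k\ge1$, periodic in $k$ with period $P$, so that $I(\cdot,k)$ runs once through all the maps $\Sigma\to\cl I$ in each period.

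For $L\ge0$ put $\ell=TL$ and $G_L=V^\ell\times W^L$. We write its elements as
\[
(u,w)=(u_1+w_1,\dots,u_\ell+w_\ell;\,w_{\ell+1},\dots,w_{\ell+L}),\qquad u_k\in U,\ w_k\in W .
\]
Call a subset of $G_L$ \emph{causal} if it is the graph of a map $u\mapsto w$, defined on all of $U^\ell$, in which $w_k$ depends only on the $u_i$ with $i\le k$. Let $H=V^\ell\times W^{L+1}$. For $s\in\Sigma$ define an injective homomorphism $\iota_s:G_L\to H$ by
\[
\iota_s(u,w)=(u,w'),\qquad w'_k=\pi_{I(s,k)}u_k+w_{k-1}\quad(1\le k\le\ell+L+1),
\]
where $w_0=0$ and $u_k=0$ for $k>\ell$. Note the delay of one step in the last term. Put $E_0=G_0=\{0\}$ and
\[
E_{L+1}=\{(s,\iota_s(a)):s\in\Sigma,\ a\in E_L\}\subset V^T\times H=G_{L+1}.
\]
By induction each $E_L$ is causal. In particular $|E_L|=Q^{bTL}$.

\smallskip
\emph{Differences.} Number the $n=r\ell$ coordinates of $V^\ell=\F^n$ from right to left as $1,\dots,n$. Let $I_s\subset\{1,\dots,n\}$ be the set of coordinates of the subspace $\F^{I(s,1)}\times\dots\times\F^{I(s,\ell)}$. We claim:
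\begin{equation}\label{lead}
\begin{minipage}{0.82\textwidth}
if $a\ne a'$ are in $E_L$, then the $V^\ell$-component of $\iota_s(a-a')$ is non-zero, and its leftmost non-zero coordinate belongs to $I_s$.
\end{minipage}
\end{equation}
Write $a-a'=(u,w)$ and let $k\le\ell$ be the first index with $u_k\ne0$. Since $E_L$ is causal, $w_i=0$ for $i<k$. So the first $k-1$ entries of $\iota_s(a-a')$ vanish, and the $k$-th is $u_k+\pi_{I(s,k)}u_k\in\F^{I(s,k)}\setminus\{0\}$. This proves \eqref{lead}.

The sets $I_s$ are balanced when $\ell\ge P$. Indeed the vector $\frac1p-\frac121_I\in\mathbb R^r$ has mean zero as $I$ runs over $\cl I$. Also $I(s,k)$ and $I(s',k)$ are independent over a period when $s\ne s'$. So if we extend the vectors $\omega^s$ to the next multiple of $P$ blocks, they become orthogonal, with squared norms at most $2n/4$. Bessel's inequality gives \eqref{bessel}.

\smallskip
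\emph{The induction.} Let $L$ be so large that $\ell\ge P$ and $n\ge\max(B,\vp^{-1}\log B)$. Consider coefficients $x=(x_{s,a})$, for $s\in\Sigma$ and $a\in E_L$, with $|||x|||_p\le1$. By density we may assume that $\tau$ is finite and that $x_{s,a}\in M$. Let $\chi_g$ denote the character associated with a group element $g$. The polynomial to be estimated is
\[
f=\sum_s\chi_s\otimes g_s,\qquad g_s=\sum_{a\in E_L}\chi_{\iota_s(a)}\otimes x_{s,a}\in\cl N=L_\infty(\widehat H)\otimes M .
\]
Let $H_m\subset H$ be the subgroup on which the coordinates of $V^\ell$ numbered $m+1,\dots,n$ vanish. Let $\cl N_m$ consist of the elements of $\cl N$ with Fourier spectrum in $H_m$. Since $H_{m-1}$ has index $Q$ in $H_m$, the map $\E_{m-1}$ acts on $\cl N_m$ as an average of $Q$ translations, one of which is the identity. So \eqref{reg} holds.

The map $\E_m-\E_{m-1}$ keeps the frequencies whose leftmost non-zero coordinate is number $m$. By \eqref{lead}, it annihilates $g_s^*g_s$ when $m\notin I_s$, and $\E_0(g_s^*g_s)=\sum_ax_{s,a}^*x_{s,a}$. Moreover, by \eqref{sup},
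\[
\sum_s\|g_s\|_p^p\le K_p(E_L)^p\sum_s|||(x_{s,a})_a|||_p^p\le2K_p(E_L)^p .
\]
Theorem \ref{mart} with $f_s=|g_s|$ therefore gives
\[
\Big\|\sum|g_s|\Big\|_p\le\max\{2\lambda K_p(E_L),Be^{\vp n}\}.
\]
The same holds for $\sum|g_s^*|$. By \eqref{cs} and \eqref{T},
\[
K_p(E_{L+1})\le\max\{e^{\vp rT}K_p(E_L),\,Be^{\vp rTL}\}.
\]
It follows that $K_p(E_L)\le Ce^{\vp rTL}\le CQ^{\vp rTL}$, with $C$ independent of $L$.

Finally take the largest $L$ with $Q^{r(T+1)L}\le N$. Then $|G_L|\le N$, $K_p(E_L)\le CN^\vp$ and $|E_L|\ge cN^{\frac2p\frac T{T+1}}\ge cN^{\frac2p-\vp}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta>0$. Choose a rational $p_1\ge p$ with $2/p_1\ge2/p-\eta$. Then choose a large prime $Q$ such that the Dirichlet kernel of $\{0,\dots,Q-1\}$ has $L_1$-norm at most $Q^\eta$. By Theorem \ref{field} and Lemma \ref{mono} there is $E\subset(\Z/Q\Z)^d$ with
\[
Q^d\le N,\qquad|E|\ge cN^{2/p-2\eta},\qquad K_p(E)\le CN^\eta .
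\]
Lift $E$ to $\tilde E\subset\{0,\dots,Q-1\}^d\subset\Z^d$. Applying the inequality for $E$ on each coset of the $Q$-torsion subgroup of $\T^d$, we get $K_p(\tilde E)\le K_p(E)$.

Now consider the operator which projects an operator valued function on $\T^d$ onto the frequencies $\{0,\dots,Q-1\}^d$, and then restricts it to the curve $(t,Qt,\dots,Q^{d-1}t)$. Its norm is at most $1$ on $L_2$ and at most $Q^{\eta d}\le N^\eta$ on $L_\infty$. By interpolation, the set of integers whose digits in base $Q$ form an element of $\tilde E$ has $K_p\le CN^{2\eta}$. It is contained in $[0,N)$.

We may assume $\vp<1$. Let $k=\lceil N^{\vp/2}\rceil$, apply the above with $\lfloor N/k\rfloor$ in place of $N$, and take the union of $k$ disjoint translates inside $\{1,\dots,N\}$. This set has at least $ck^{1-2/p}N^{2/p-2\eta}$ elements and its constant is at most $CkN^{2\eta}$. If $4\eta<\vp(1-2/p)$, the theorem follows for large $N$. For bounded $N$ it is trivial.
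\end{proof}

\section{Application to subspaces of $\pmb{\ell_p^N}$}\label{s3}

If we do not insist on characters, the loss in the constant can be removed.

\begin{thm}\label{small}
Let $0<p<\infty$ and $\vp>0$. For every large $n$ there is a set $\Omega$ with
\[
|\Omega|\le n^{\max(1,p/2)+\vp}
\]
and there are functions $\xi_1,\dots,\xi_n:\Omega\to\{-1,1\}$, orthonormal for the uniform probability, such that $K_p(\xi)\le C$. The constant $C$ depends only on $p$ if $p\ge2$, and only on $p$ and $\vp$ if $p<2$.
\end{thm}

In the language of operator spaces (see \cite[\S1]{P}) this reads as follows. Here $R_p^n$ and $C_p^n$ are the row and column subspaces of $S_p^n$.

\begin{cor}
Let $1\le p<\infty$ and $0<\alpha<\min(1,2/p)$. Then $\ell_p^N$ has a subspace of dimension $n=[N^\alpha]$ which is completely $C_{p,\alpha}$-isomorphic to $R_p^n+C_p^n$ if $p\le2$, and to $R_p^n\cap C_p^n$ if $p\ge2$.
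\end{cor}

So the answer to Pisier's question is positive. The exponent $\min(1,2/p)$ cannot be increased, even for Hilbertian subspaces in the Banach space sense \cite{FLM}.

\begin{lem}\label{hash}
Let $2<p<\infty$, $h=\lceil p/2\rceil$ and $\gamma=\min(2/p,1-2/p)$. Let $E\subset\F_2^d$ be non-empty, $d\ge1$, and let $A=K_p(E)$. There is a $\pm1$-valued orthonormal system $(\xi_a)_{a\in E}$ with $K_p(\xi)\le3\alpha_p\alpha_{2h}$, on a uniform probability space with at most $2^d(2dA^{2/\gamma})^{2h+1}$ points.
\end{lem}

\begin{proof}
Let $\mathbb K$ be a field of characteristic $2$ with $m$ elements, where $dA^{2/\gamma}\le m\le2dA^{2/\gamma}$. Let $\phi$ be a uniformly chosen polynomial over $\mathbb K$ of degree less than $2h$. The signs $\eta_c(\phi)=(-1)^{{\rm Tr}\,\phi(c)}$, $c\in\mathbb K$, are $2h$-wise independent. So $K_p(\eta)\le\alpha_p\alpha_{2h}$ by Lemma \ref{mono}.

We view $a\in\F_2^d$ as a polynomial of degree less than $d$, which can be evaluated at $j\in\mathbb K$. Put
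\[
\xi_a(t,j,\phi)=\chi_a(t)\,\eta_{a(j)}(\phi).
\]
These functions are orthonormal, on a space of $2^dm^{2h+1}$ points.

Let $|||x|||_p\le1$ and $f=\sum\chi_a\otimes x_a$. Let $\E^j$ be the Fourier projection onto the subgroup $\{a:a(j)=0\}$, which is a conditional expectation, and let $\E$ be the mean in $t$. For fixed $t$ and $j$, we group the terms according to the value of $a(j)$ and use $(K_p)$ for $\eta$. After averaging we get
\begin{equation}\label{cond}
\Big\|\sum\xi_a\otimes x_a\Big\|_p^p\le K_p(\eta)^p\,\frac1m\sum_j\Big(\|\E^j(f^*f)\|_{p/2}^{p/2}+\|\E^j(ff^*)\|_{p/2}^{p/2}\Big).
\end{equation}
Consider the map $F\mapsto(\E^jF-\E F)_j$, with the uniform probability on $j$. Its norm is at most $2$ on $L_1$ and on $L_\infty$. On $L_2$ it is at most $(d/m)^{1/2}$, because a non-zero $a$ has fewer than $d$ roots. So its norm on $L_{p/2}$ is at most $2(d/m)^\gamma\le2A^{-2}$.

For $F=f^*f$ or $ff^*$ we have $\|F\|_{p/2}\le A^2$ and $\|\E F\|_{p/2}\le1$. Hence the right side of \eqref{cond} is at most $2\cdot3^{p/2}K_p(\eta)^p$.
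\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $p>2$ and $\eta>0$. We apply Theorem \ref{field} with a rational exponent slightly larger than $p$ and with $Q$ a power of $2$, and then Lemma \ref{mono}. For large $n$ this gives $E\subset\F_2^d$ with $|E|=n$, $2^d\le n^{p/2+\eta}$ and $K_p(E)\le n^\eta$. If $\eta$ is small enough, Lemma \ref{hash} gives the result. The case $p=2$ is trivial.

If $p<2$, choose $2<p_1<2+\vp$ with $p_1'>p$, and take the system just obtained for $p_1$ and $\vp/2$. By duality it satisfies $(K_{p_1'})$, and Theorem \ref{extra} gives $(K_p)$.
\end{proof}

\section{Unconditional sets of matrix units in $\pmb{S_p}$}\label{s4}

A set $\Gamma\subset\mathbb N\times\mathbb N$ is a $\sigma(p)$-set ($p>2$) if the matrix units $(e_a)_{a\in\Gamma}$ form an unconditional basic sequence in $S_p$, see \cite{Har,HNO}. For a scalar $n\times n$ matrix $x$, let $r_i$ and $c_j$ be the Euclidean norms of its rows and columns, and put
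\[
\nu(x)=\Big(\sum r_i^p+\sum c_j^p\Big)^{\frac1p},\qquad K(\Gamma)=\sup\{\|x\|_p:{\rm supp}\,x\subset\Gamma,\ \nu(x)\le1\}.
\]
We always have $\nu(x)\le2^{1/p}\|x\|_p$, so the unconditionality constant of $\Gamma$ is at most $2K(\Gamma)$. By the Khintchine inequality, with independent signs $\epsilon_a$,
\begin{equation}\label{khin}
\Big(\E\Big\|\sum\epsilon_ax(a)e_a\Big\|_p^p\Big)^{\frac1p}\le\alpha_p\,\nu(x).
\end{equation}
Here the coefficients are scalars, and random selection gives a result with no loss.

\begin{thm}\label{sigma}
Let $2<p<\infty$. Let $\Gamma\subset\{1,\dots,n\}^2$ contain each point independently with probability $\delta=n^{\frac2p-1}$. Then $\E K(\Gamma)^p\le C_p$.
\end{thm}

\begin{cor}\label{exact}
For every $p>2$ there is a $\sigma(p)$-set which is not a $\sigma(q)$-set for any $q>p$.
\end{cor}

\begin{cor}\label{below}
Let $0<s<2$ and $\vp>0$. There is $C$ such that, for all large $n$, the space $S_s^n$ contains a $C$-unconditional set of at least $n^{2-\vp}$ matrix units.
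\end{cor}

The idea of describing an extremal element by a small random sample goes back to \cite{B}, and is familiar from the method of containers \cite{BMS,ST}. Passing to the conditional law given the sample is in the spirit of \cite{MNSZ}. Here it produces a martingale, which allows us to add up the different scales.

\begin{proof}[Proof of Theorem \ref{sigma}]
Put $\theta=1-\frac2p$, $\beta=\frac1{7p}$ and $\vp=\frac{\beta\theta}4$. Let $m$ be a large integer depending only on $p$, and let $\kappa=(25+2p)2^{-m}/\vp$. We may assume that $n$ is large. By H\"older's inequality, a matrix $y$ supported in $l$ rows, or in $l$ columns, satisfies
\begin{equation}\label{two}
\|y\|_p\le\|y\|_2\le l^{\theta/2}\nu(y).
\end{equation}
In particular $K=K(\Gamma)\le\delta^{-1/2}\le\sqrt n$. We write $\|\cdot\|_{L_p}$ for the $L_p$-norm of a scalar or $S_p$-valued random variable.

Rounding an extremal matrix towards zero, we find $x=x(\Gamma)$ supported in $\Gamma$, with entries in $n^{-1}(\Z+i\Z)$, such that $\nu(x)\le1$ and $\|x\|_p\ge K-2$. There are at most $n^{5l}$ matrices with entries in this lattice, of modulus at most $1$, of which at most $l$ are non-zero.

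\medskip
\noindent\textbf{Step 1.} \emph{There is a random matrix $D$ such that}
\begin{equation}\label{dec}
\nu(D)\le n^{2\vp}\sqrt\delta\qquad\text{and}\qquad\|x-D\|_{L_p}\le C_p+\tfrac1{10}\|K\|_{L_p}.
\end{equation}
Give the position $a=(i,j)$ the weight $\mu(a)=|x(a)|^2(r_i^{p-2}+c_j^{p-2})$. The total weight is at most $1$, and $\nu(x1_Z)^p\le\mu(Z)$ for every set $Z$. Order the support of $x$ by decreasing weight. Let $A_k$ be the set of positions with rank in $[2^k,2^{k+1})$, and let $x_k=x1_{A_k}$. The matrix $\sum_{k<m}x_k$ has norm at most $2^{m/2}$. From now on, sums are over $m\le k\le2\log_2n$.

Split $A_k$ into $2^{k-m}$ groups of $2^m$ entries, completing with zeros if needed. In each group, independently, choose one entry uniformly at random and multiply it by $2^m$. Let $x_k'$ be the resulting matrix. Given $\Gamma$, it has mean $x_k$. By symmetrization over the groups and \eqref{khin}, for any fixed signs $\epsilon_k$,
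\begin{equation}\label{samp}
\Big\|\sum\epsilon_k(x_k-x_k')\Big\|_{L_p}\le2^{m+1}\alpha_p .
\end{equation}

Let $\cl F_k$ be generated by $x'_k$ and by the $x_l,x_l'$ with $m\le l\le k-m$, and write $\E_k=\E(\,\cdot\,|\cl F_k)$. These matrices have at most $5\cdot2^{k-m}$ non-zero entries altogether, so $\cl F_k$ has at most $n^{25\cdot2^{k-m}}$ atoms. Put $\pi=n^{2\vp}\delta$ and
\[
Z_k=\{a:\mathbb P(a\in A_k\,|\,\cl F_k)>\pi\},\qquad b_k=x_k1_{Z_k},\qquad D=\sum\E_k(x_k-b_k).
\]
By Cauchy--Schwarz, the entry of $\E_k(x_k-b_k)$ at $a$ has squared modulus at most $\pi\,\E_k|x(a)|^2$. As $\nu^p$ is a convex increasing function of the squared moduli of the entries, $\nu(\E_k(x_k-b_k))\le\sqrt\pi$. Summing over $k$ gives the first part of \eqref{dec}.

We have $|Z_k|\le2^k/\pi$. For a fixed set $Z$ of at most this size, Chernoff's bound gives
\[
\mathbb P(|\Gamma\cap Z|\ge\kappa2^k)\le(en^{-2\vp}/\kappa)^{\kappa2^k}\le n^{-\vp\kappa2^k}=n^{-(25+2p)2^{k-m}}.
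\]
The set $Z_k$ takes at most $n^{25\cdot2^{k-m}}$ values. Hence, outside an event of probability at most $2n^{-2p}$, we have $|\Gamma\cap Z_k|\le\kappa2^k$ for all $k$. Each point of $A_k$ has weight at most $2^{1-k}\mu(A_{k-1})$. So outside this event $\sum\mu(A_k\cap Z_k)\le2\kappa$. By the definition of $K$, and since $K\le\sqrt n$ everywhere, for any fixed signs
\begin{equation}\label{likely}
\Big\|\sum\epsilon_kb_k\Big\|_{L_p}\le(2\kappa)^{1/p}\|K\|_{L_p}+1 .
\end{equation}

Put $v_k=x_k-x_k'-b_k$. Since $x_k'$ is $\cl F_k$-measurable,
\[
\sum x_k-D=\sum b_k+\sum(v_k-\E_kv_k).
\]
Now $\cl F_k\subset\cl F_{k+m}$, and $v_k$ is $\cl F_{k+m}$-measurable. So on each residue class of $k$ modulo $m$, the $v_k-\E_kv_k$ are martingale differences. The space $S_p$ is UMD. Thus martingale differences are unconditional in $L_p(S_p)$, and Stein's inequality $\|\sum\epsilon_k\E_kv_k\|_{L_p}\le C_p\|\sum\epsilon_kv_k\|_{L_p}$ holds for increasing filtrations and independent random signs (see \cite[Ch. 4 and 5]{HNVW}). Therefore, with random signs,
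\[
\Big\|\sum(v_k-\E_kv_k)\Big\|_{L_p}\le C'_p\,m\Big\|\sum\epsilon_kv_k\Big\|_{L_p},
\]
where $C_p'$ does not depend on $m$. We fix $m$ so large that $(1+C_p'm)(2\kappa)^{1/p}\le\frac1{10}$. Then \eqref{samp} and \eqref{likely} give the second part of \eqref{dec}.

\medskip
\noindent\textbf{Step 2.} \emph{Let $J$ be the matrix with all entries equal to $1$. On the event $\|1_\Gamma-\delta J\|_\infty\le n^{\frac1p+\beta}$ we have}
\begin{equation}\label{point}
\|x\|_p\le3\|x-D\|_p+5 .
\end{equation}
Let $\|g\|_{p'}\le1$. Let $g_0$ be the part of the singular value decomposition of $g$ with singular values at most $n^{-\beta}$. Then $\|g_0\|_2^2\le n^{-\beta(2-p')}\le n^{-\beta\theta}$.

The matrix $g-g_0$ is a contraction of rank at most $n^{2\beta}$. So its entries can be written $\langle\phi_i,\psi_j\rangle$, with $\sum\|\phi_i\|^2\le n^{2\beta}$ and $\sum\|\psi_j\|^2\le n^{2\beta}$. Call the row $i$ heavy if $\|\phi_i\|^2>n^{3\beta-1}$, and define heavy columns in the same way. There are at most $n^{1-\beta}$ of each. Write $g-g_0=g_1+g_2+g_3$, where $g_1$ is the part in the heavy rows and $g_2$ is the remaining part in the heavy columns. All the $g_l$ satisfy $\|g_l\|_2\le\|g_l\|_{p'}\le1$.

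For $l=0,1,2$, \eqref{two} and \eqref{dec} give $|\langle D,g_l\rangle|\le n^{2\vp-\beta\theta/2}=1$. Hence $|\langle x,g_l\rangle|\le\|x-D\|_p+1$.

The matrix $(|g_3(i,j)|^2)$ has entries $\langle\phi_i\otimes\bar\phi_i,\psi_j\otimes\bar\psi_j\rangle$ on the light rows and columns, and vanishes elsewhere. So its trace norm is at most $n^{6\beta-1}$, and
\[
\|g_31_\Gamma\|_2^2\le\delta\|g_3\|_2^2+n^{\frac1p+\beta}n^{6\beta-1}\le2\delta .
\]
Since $x$ is supported in $\Gamma$ and $\|x\|_2\le\delta^{-1/2}$, we get $|\langle x,g_3\rangle|\le\sqrt2$. This proves \eqref{point}.

\medskip
By the matrix Bernstein inequality \cite[Th. 1.6]{Tr},
\[
\mathbb P(\|1_\Gamma-\delta J\|_\infty\ge t)\le2n\exp\big(-t^2/(2\delta n+2t/3)\big).
\]
So the event of Step 2 fails with probability at most $n^{-p}$. From \eqref{dec} and \eqref{point} we obtain $\|K\|_{L_p}\le3C_p+8+\frac3{10}\|K\|_{L_p}$, and the theorem follows.
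\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
By Theorem \ref{sigma} and Chernoff's bound, for each large $n$ there is $\Gamma_n$ with $K(\Gamma_n)\le C_p$, each row and column of which has between $\frac12n^{2/p}$ and $2n^{2/p}$ points. Place these sets in disjoint diagonal blocks. Since $\|\cdot\|_p^p$ and $\nu^p$ are additive over the blocks, we get a $\sigma(p)$-set.

Let $q>p$. We have $\|1_{\Gamma_n}\|_q\ge|\Gamma_n|/n\ge\frac12n^{2/p}$. By \eqref{khin} for the exponent $q$, some choice of signs on $\Gamma_n$ gives a matrix of norm $O(n^{1/p+1/q})$ in $S_q$. The ratio is unbounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{below}]
Choose $p>2$ with $q=p'>s$ and $2/p>1-\vp$, and let $\Gamma=\Gamma_n$ be as above. We run the extrapolation of \cite{P,PR} with diagonal densities. We regard an $n\times n$ matrix as the upper right corner of a $2n\times2n$ matrix. Let $\alpha=\frac1s-\frac12$ and
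\[
\Delta_s(x)=\inf_f\Big(\sum_{i,j}\frac{|x_{ij}|^2}{(f_i^\alpha+f_{n+j}^\alpha)^2}\Big)^{\frac12},
\]
where $f$ runs over the strictly positive diagonal matrices of trace $1$. This quantity depends only on the $|x_{ij}|$, and $\|x\|_s\le C\Delta_s(x)$ by H\"older's inequality. It remains to prove the converse for $x\ne0$ supported in $\Gamma$.

Write $x=f^\alpha y+yf^\alpha$ with $\|y\|_2\le2\Delta_s(x)$. Put $\alpha'=\frac1q-\frac12$ and $z=f^{\alpha'}y+yf^{\alpha'}$. The matrix $z$ is supported in $\Gamma$, so its norm in the dual of $\nu$ is at most $K(\Gamma)\|z\|_q$. Thus $z=z'+z''$ with
\[
\sum r_i(z')^q+\sum c_j(z'')^q\le(K(\Gamma)\|z\|_q)^q .
\]
Let $g$ be the density proportional to these $2n$ terms, slightly perturbed so as to be strictly positive. Then
\[
\sum|z_{ij}|^2(g_i^{\alpha'}+g_{n+j}^{\alpha'})^{-2}\le C\|z\|_q^2 .
\]
Let $\tilde f=(f+g)/2$. Fix $i,j$, and put $t=\max(f_i,f_{n+j})$ and $\tilde t=\max(\tilde f_i,\tilde f_{n+j})$. Since $t\le2\tilde t$ and $\alpha'<\alpha$,
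\[
|x_{ij}|\,\tilde t^{-\alpha}\le2|y_{ij}|(t/\tilde t)^\alpha\le C|y_{ij}|(t/\tilde t)^{\alpha'}\le C'|z_{ij}|(g_i^{\alpha'}+g_{n+j}^{\alpha'})^{-1}.
\]
Using $\tilde f$ in the definition of $\Delta_s$, and then Theorem \ref{holder}, we find
\[
\Delta_s(x)\le C\|z\|_q\le C'\|x\|_s^\gamma\,\Delta_s(x)^{1-\gamma}.
\]
Hence $\Delta_s(x)\le C''\|x\|_s$.
\end{proof}

\begin{rem}
The count of the atoms of $\cl F_k$ is where the proof of Theorem \ref{sigma} needs scalar entries. We do not know whether random sets satisfy the corresponding inequality with operator entries when $2<p<4$, even up to a factor $n^{o(1)}$.
\end{rem}

\end{document}
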